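\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Gg}{\mathcal G}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ii}{\mathcal I}
\newcommand{\Pp}{\mathbb P}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Supp}{Supp}

\begin{document}
\title{On the number of moduli of a surface of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a minimal surface of general type with $K^2$ large has at most $3(9\chi-K^2)+3$ moduli, and we determine the surfaces which attain this bound.
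\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

The problem of bounding the number of moduli of a surface goes back to Castelnuovo and Enriques (see \cite{En}). Let $S$ be a minimal complex surface of general type and let $M(S)$ be the dimension of its Kuranishi space, so that
$$10\chi-2K^2\leq M(S)\leq h^1(S,T_S).$$
Enriques counted moduli by projecting $S$ to a plane and deforming the branch curve. Ciliberto and Flamini \cite{CF} proved that this curve has only nodes and cusps, as his method requires, and deduced a bound for $M(S)$ when $K$ is very ample. For arbitrary $S$ one has the bounds $10\chi+3K^2+108$ of Catanese \cite{Ca}, $11\chi+K^2$ of Guerra and Pirola \cite{GP}, and $10\chi+\frac52K^2+4$ of Sun \cite{Su}. If there is a smooth canonical curve, then $M(S)\leq 10\chi+q+1$ (see \cite{Ca}).

None of these bounds decreases as $K^2$ grows, although the surfaces on the Bogomolov--Miyaoka--Yau line $K^2=9\chi$ are rigid. Close to that line, for $K^2\geq\frac{96}{11}\chi$ and $K$ ample, Reider \cite{Re1} proved that $h^1(S,T_S)\leq 36(9\chi-K^2)$. In this paper we find the optimal inequality of this type, with no restriction on $K^2/\chi$, on the canonical system or on the irregularity.

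\begin{theorem}\label{thm:main}
There is an integer $k_0$ such that every minimal surface $S$ of general type with $K^2\geq k_0$ satisfies
$$M(S)\leq h^1(S,T_S)\leq 3(9\chi-K^2)+3.$$
The second inequality is an equality if and only if $S$ is a holomorphic fibre bundle, whose fibre has genus $2$ and whose monodromy is trivial or generated by the hyperelliptic involution. In that case the first one is an equality too.
\end{theorem}

Thus the Bogomolov--Miyaoka--Yau inequality sharpens to $K^2\leq 9\chi+1-\frac13h^1(S,T_S)$. The extremal surfaces exist for all values of $\chi$. The bound is smaller than the three general bounds above as soon as $K^2>4\chi$; near the Noether line those remain better. Since the surfaces with $K^2<k_0$ form a bounded family, $h^1(S,T_S)-3(9\chi-K^2)$ is bounded above over all minimal surfaces of general type. Our $k_0$ is very large, and we do not know whether the hypothesis $K^2\geq k_0$ can be dropped.

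We will deduce Theorem \ref{thm:main} from a more precise statement, whose first two parts hold for all $K^2$.

\begin{theorem}\label{thm:main2}
Let $S$ be a minimal surface of general type.
\begin{enumerate}[\rm (i)]
\item If $K^2\geq\frac{26}3\chi$, then $h^1(S,T_S)\leq\frac83(9\chi-K^2)+3$.
\item If $S$ has a genus $2$ fibration over a curve of genus $b\geq2$, then $h^1(S,T_S)\leq 3(9\chi-K^2)+3-(\chi-b+1)$.
\item In all other cases, if $K^2\geq k_0$, then $h^1(S,T_S)\leq 3(9\chi-K^2)-K^2/1000$.
\end{enumerate}
\end{theorem}

The idea of applying Bogomolov's inequality to the universal extension of $T_S$ is due to Reider \cite{Re1} (see also \cite{Re2} and \cite{BZ}). We combine it with Simpson's Higgs field \cite{Si}, with Catanese's use of a canonical curve, and with a method for bounding the rank of a subsheaf of a trivial bundle. In this method one alternately removes a point and passes to a subsheaf which maximizes a linear combination of Chern characters. It is related to the kernel bundles of \cite{La} and to the Brill--Noether wall of \cite{Fe}, \cite{Li}, but it needs no derived categories.

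In \S\ref{S:sheaves} we introduce an invariant $p$ measuring the sheaves which map to the cotangent bundle, and in \S\ref{S:count} we set up the counting method. Surfaces with large $p$ are treated in \S\ref{S:large}. The remaining ones are treated in \S\ref{S:fibred} if they have a fibration of small genus, and in \S\ref{S:nonfibred} if they do not. The two theorems are proved in \S\ref{S:proofs}. In \S\ref{S:hilb} we apply them to Hilbert schemes and to projections.

\section{Sheaves mapping to the cotangent bundle}\label{S:sheaves}

Here we fix the notation, list the known results which are used throughout, and define the invariant $p$.

\subsection{Notation and known results}
From now on $S$ is a minimal surface of general type over $\mathbb C$, with tangent and cotangent bundles $T$ and $\Omega$. We set
$$k=K^2,\qquad e=c_2(S),\qquad \delta=9\chi-k,\qquad h=h^1(S,T).$$
Recall that $2\chi-6\leq k\leq9\chi$. For a coherent sheaf $\Ff$ we write $\deg\Ff=K\cdot c_1(\Ff)$ and $\ch\Ff=\frac12c_1(\Ff)^2-c_2(\Ff)$. The \emph{degree} of a divisor $D$ is $K\cdot D$. By Noether's formula,
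\begin{equation}\label{eq:noether}
\ch T=\tfrac12k-e=\tfrac32k-12\chi,\qquad 3\delta=\tfrac14(9e-3k)=\tfrac38k-\tfrac94\ch T.
\end{equation}

A \emph{polarization} is a nef $\mathbb Q$--divisor $H$ which is not numerically trivial. The \emph{$H$--slopes} of a torsion--free sheaf $\Ff$ are the slopes of its Harder--Narasimhan quotients, and $\mu^-_H(\Ff)$ is the smallest of them. When $H$ is not mentioned, $H=K$. We let $\Ff^+$ be the part of the Harder--Narasimhan filtration with positive slopes. Note that $\ch\Ff\leq\ch\Ff^{\vee\vee}=\ch\Ff^\vee$.

A \emph{fibration} is a surjective morphism with connected fibres from $S$ to a smooth curve. Its \emph{genus} $g\geq2$ is that of the general fibre, and $b$ is the genus of the base. We need the following facts.

\begin{enumerate}[(F1)]
\item A torsion--free sheaf, or Higgs sheaf, $\Ff$ of rank $r$ which is stable for a polarization $H$ satisfies $\ch\Ff\leq c_1(\Ff)^2/2r$ (see \cite{Bo}, \cite{Si}). One reduces to the usual statement by taking the double dual and adding to $H$ a small ample class, which preserves stability.
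\item No invertible subsheaf of $\Omega$ is big \cite{Bo}, and the slopes of $T$ are non--positive \cite{Mi}.
\item One has $q\leq\chi+3$. For a fibration, $q\leq b+g$ and $\chi_f:=\chi-(g-1)(b-1)\geq0$, with $\chi_f=0$ if and only if it is a fibre bundle \cite{Be}.
\item Three or more connected, pairwise disjoint, numerically proportional effective divisors are rational multiples of fibres of one fibration \cite{To}, \cite{Pe}.
\end{enumerate}

By (F1) and the Hodge index theorem, a stable $\Ff$ satisfies $\ch\Ff\leq(\deg\Ff)^2/2rk$. Hence, if $\Ff$ has a filtration with stable quotients whose slopes all lie in $[0,m]$, or all lie in $[-m,0]$, then
\begin{equation}\label{eq:bog}
\ch\Ff\leq m\,|\deg\Ff|/2k.
\end{equation}
When the slopes have one sign, one may always take $m=|\deg\Ff|$.

\subsection{The invariant $p$}

\begin{definition}
Let $\Gg$ be the class of torsion--free sheaves $G$ with non--negative slopes, endowed with a map $\varphi:G\to\Omega$ whose kernel has non--positive slopes. We allow $G=0$. We let $p$ be the maximum of $\ch G$ for $G\in\Gg$.
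\end{definition}

The maximum exists by the next lemma. Since $\Omega\in\Gg$, we have $p\geq\ch T$.

\begin{lemma}\label{lem:higgs}
If $G\in\Gg$, then $\deg G\leq k$ and $\ch G\leq(\deg G)^2/6k$.
\end{lemma}

\begin{proof}
Set $d=\deg G$. By (F2), $d\leq\deg\varphi(G)\leq k$. Give $E=G\oplus\Oc_S$ the Higgs field $\theta$ which is zero on $\Oc_S$ and is $\varphi:G\to\Oc_S\otimes\Omega$ on $G$. Filter $E$ by saturated $\theta$--invariant subsheaves, with stable quotients $E_1\subset E,E_2,\ldots$ of slopes $\mu_1\geq\mu_2\geq\dots\geq0$. If $\mu_1\leq d/3$ we conclude by \eqref{eq:bog}.

Suppose $\mu_1>d/3$, so that $\rk E_1\leq2$. The kernel of $\theta$ has non--positive slopes, so $\theta$ is not zero on $E_1$. Hence $E_1$ meets the summand $\Oc_S$ and, being saturated, contains it. Thus $E_1=\Oc_S\oplus N$, where $N$ has rank one and positive degree, and injects into $\Omega$. By (F2), $c_1(N)^2\leq0$, so $\ch E_1\leq0$. The other quotients have total degree less than $d/3$, whence $\ch G\leq d^2/18k$.
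\end{proof}

\begin{lemma}\label{lem:ranktwo}
If $G\in\Gg$ and $\ch G>0$, there is a subsheaf $G'\subseteq G$ with positive slopes, such that $\ch G'\geq\ch G$ and $\varphi(G')$ has rank two.
\end{lemma}

\begin{proof}
Choose $G'$ of minimal rank among the subsheaves with $\ch G'\geq\ch G$ and $\mu^-_{H_0}(G')\geq0$ for some polarization $H_0$. We claim that $\mu^-_H(G')>0$ for every polarization $H$.

Suppose this fails for $H$, and set $H_t=(1-t)H_0+tH$. The pairs formed by the $H_0$--slope and the $H$--slope of a quotient of $G'$ lie in a lattice and are bounded below. So $\mu^-_{H_t}(G')$ is the minimum of finitely many rational affine functions on $[0,1]$, and it vanishes at some rational $t$. Then $G'$ has an $H_t$--stable quotient $Q$ of slope zero, whose kernel has non--negative $H_t$--slopes. By (F1) and the Hodge index theorem, $\ch Q\leq0$. The kernel therefore contradicts the minimality of $G'$, and the claim follows.

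In particular $\varphi(G')\neq0$. If $\varphi(G')$ had rank one, its first Chern class would be positive on all polarizations. By the Zariski decomposition such a class is big, against (F2).
\end{proof}

\subsection{Extensions of the tangent bundle}
A linear map $W\to H^1(T)$ defines an extension
$$0\to T\to T_W\to W\otimes\Oc_S\to0.$$
The slopes of $T_W$ are non--positive, and $H^0(T_W)=0$ if $W$ is a subspace of $H^1(T)$. A map $T\to\Ff$ extends to $T_W$ when $W$ goes to zero in $H^1(\Ff)$. If $A$ is a torsion--free quotient of $T_W$ with non--positive slopes, then $A^\vee\subseteq T_W^\vee$ belongs to $\Gg$, so that
\begin{equation}\label{eq:quot}
\ch A\leq\min\{p,\ (\deg A)^2/6k\}.
\end{equation}

\section{Counting by cuts}\label{S:count}

In this section $R$ is a torsion--free sheaf with non--positive slopes and $H^0(R)=0$, endowed with a map $\pi:R\to W\otimes\Oc_S$. Its subsheaves inherit these data. We bound $\rk R$ in terms of the additive functions
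$$w_\ve(\Ff)=-\ch\Ff-\ve\deg\Ff,\qquad \psi=w_{1/2}.$$
Note that $\psi(T)=e$.

\subsection{Cuts}
Let $W_R\subseteq W$ be the smallest subspace with $\pi(R)\subseteq W_R\otimes\Oc_S$, and set $P_R=(W_R\otimes\Oc_S)/\pi(R)$. If $R\neq0$ and $\pi$ is injective, then $P_R\neq0$, because $H^0(R)=0$.

Let $x\in\Supp P_R$. There is a non--zero linear form $s$ on $W_R$ which vanishes on the image of the fibre of $R$ at $x$. The map $s\circ\pi$ is not zero, and gives an exact sequence
$$0\to R'\to R\to\Ii_Y(-D)\to0,$$
where $D\geq0$, the scheme $Y$ has finite length $|Y|$, and $x\in Y\cup D$. We call this a \emph{cut} of $R$ at $x$. One has
\begin{equation}\label{eq:cut}
w_\ve(\Ii_Y(-D))=|Y|-\tfrac12D^2+\ve K\cdot D.
\end{equation}
If $\pi$ is injective and $P_R$ is a torsion sheaf, then $W_{R'}=\ker s$, and we have
\begin{equation}\label{eq:torsion}
0\to P_{R'}\to P_R\to\Oc_S/\Ii_Y(-D)\to0.
\end{equation}

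Suppose that $K\cdot D<k$, or that $D$ is supported on fibres of a fibration. If $D\neq0$, then $D\cdot(K-D)$ is even, and positive by the Hodge index theorem. If $D=0$, then $Y\neq\emptyset$. In both cases
\begin{equation}\label{eq:psi}
\psi(\Ii_Y(-D))\geq1.
\end{equation}
Cutting repeatedly, we obtain:

\begin{lemma}\label{lem:simple}
Let $\pi$ be injective. If $\deg R>-k$, or if $P_R$ is supported on finitely many fibres of a fibration, then $\rk R\leq\psi(R)$.
\end{lemma}

\subsection{Cores and chains}
Fix a rational $\ve\in(0,\frac12)$ and write $w=w_\ve$. Assume that $k\geq4/\ve^2$ and $\deg R\geq-3k$.

A subsheaf $R'\subseteq R$ is \emph{admissible} if $R/R'$ is zero or torsion--free with non--positive slopes. Admissibility is transitive, and the kernel of a cut is admissible. By \eqref{eq:bog}, the values of $w$ on admissible subsheaves are bounded above, and they form a discrete set. A \emph{core} of $R$ is an admissible subsheaf which maximizes $w$, and has the largest rank among those which do.

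\begin{definition}
A \emph{chain} is a sequence $R\supseteq R_0\supset R_1\supset\dots\supset0$, where $R_0$ is a core of $R$, and $R_{i+1}$ is a core of the kernel $R_i'$ of a cut of $R_i$ at a point $x_i$. We set $Q_i=R_i/R_{i+1}$, and write $W_i,P_i$ for $W_{R_i},P_{R_i}$. The step $i$ is \emph{short} if $\deg Q_i\geq-\ve k$, and \emph{long} otherwise. A short step is \emph{deficient} if $w(Q_i)<1$.
\end{definition}

If $\pi$ is injective, chains exist and the points $x_i\in\Supp P_i$ can be chosen freely.

\begin{proposition}\label{prop:chain}
For a chain with $n$ short steps, the following hold.
\begin{enumerate}[\rm (a)]
\item All slopes of $R/R_0$ and of $R_i'/R_{i+1}$ are less than $-2\ve k$. Moreover $w(Q_i)\geq0$ and $\sum_iw(Q_i)=w(R_0)$.
\item There are at most $3/\ve$ long steps, $\rk(R/R_0)\leq 3/2\ve$, and $\rk R\leq n+5/\ve$.
\item In a short step, $R_{i+1}=R_i'$ and $Q_i=\Ii_{Y_i}(-D_i)$. If it is deficient, then $Y_i=\emptyset$, $x_i\in D_i$, $K\cdot D_i<1/\ve$, and either
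$$D_i^2=-1,\ \ w(Q_i)=\tfrac12+\ve K\cdot D_i,\qquad\text{or}\qquad D_i^2=0,\ \ w(Q_i)=\ve K\cdot D_i.$$
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $Q$ be a saturated stable subsheaf of $R/R_0$ of maximal slope $\mu\leq0$. Its preimage in $R$ is admissible and has larger rank than $R_0$, so $w(Q)<0$. By \eqref{eq:bog},
$$\ve|\deg Q|<\ch Q\leq|\mu|\,|\deg Q|/2k,$$
whence $\mu<-2\ve k$. The same applies to $R_i'/R_{i+1}$. Since $R_i$ is a core and $R_{i+1}$ is admissible in it, $w(R_{i+1})\leq w(R_i)$.

(b) The degrees of $R/R_0$ and of the $Q_i$ are non--positive, with sum at least $-3k$. So there are at most $3/\ve$ long steps and, by (a), the ranks of $R/R_0$ and of the $R_i'/R_{i+1}$ add up to at most $3/2\ve$.

(c) The first assertion follows from (a). As $K\cdot D_i\leq\ve k$, the Hodge index theorem gives $D_i^2\leq\ve K\cdot D_i$. By \eqref{eq:cut}, $w(Q_i)\geq|Y_i|+\frac\ve2K\cdot D_i$. In a deficient step we thus have $Y_i=\emptyset$ and $K\cdot D_i<2/\ve$, so that $D_i^2<4/\ve^2k\leq1$. The rest follows from \eqref{eq:cut}.
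\end{proof}

\section{Surfaces with large $p$}\label{S:large}

When $p$ is large, the universal extension has a quotient of small rank into which $T$ injects, and Lemma \ref{lem:simple} suffices.

\begin{lemma}\label{lem:start}
Let $\ve>0$ and suppose $p>\ve k$. Then there are an integer $r<1/2\ve$ and a number $y\in(0,1]$ such that
$$\frac{y^2}6-\ve y\geq\frac pk-\ve,\qquad h\leq r-2+e-k\Big(\frac y2-\frac{y^2}6\Big).$$
\end{lemma}

\begin{proof}
Set $V=H^1(T)$ and take $G_0\in\Gg$ with $\ch G_0=p$. The fibre product $\tilde G=G_0\times_\Omega T_V^\vee$ is an extension of $G_0$ by a trivial bundle. So $\tilde G\in\Gg$ and $\ch\tilde G=p$. Let $G_1$ be the part of its Harder--Narasimhan filtration with slopes greater than $2\ve k$. Since $\deg\tilde G\leq k$, we have $\rk G_1<1/2\ve$, and \eqref{eq:bog} applied to $\tilde G/G_1$ gives
$$\ch G_1\geq p-\ve(k-\deg G_1)>0.$$
Let $G_2\subseteq G_1$ be as in Lemma \ref{lem:ranktwo}. As $\deg G_2\leq\deg G_1$, Lemma \ref{lem:higgs} shows that $y=\deg G_2/k$ satisfies the first inequality.

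Let $G$ be the saturation of the image of $G_2$ in $T_V^\vee$, and $r=\rk G$. The kernel of $G_2\to T_V^\vee$ has non--positive slopes, so $\deg G\geq\deg G_2$, and $G\in\Gg$. The function $y^2/6-\ve y$ is increasing where $y$ and its value are positive. Hence the first inequality also holds for $y=\deg G/k$, which is our choice.

Let $R$ and $A$ be the kernel and the image of $T_V\to G^\vee$. Since $G\to\Omega$ is generically onto, $R\cap T=0$, so $R$ injects into $V\otimes\Oc_S$. Moreover $\deg A=-yk$ and $\deg R>-k$. By Lemma \ref{lem:simple} and \eqref{eq:quot},
$$h+2-r=\rk R\leq\psi(T)-\psi(A)\leq e+\tfrac16y^2k-\tfrac12yk.\qedhere$$
\end{proof}

\begin{proposition}\label{prop:high}
If $k\geq\frac{26}3\chi$, that is $e\leq\frac5{13}k$, then $h\leq\frac83\delta+3$.
\end{proposition}

\begin{proof}
Set $\eta=e/k-\frac13=4\delta/3k$, so that $\eta\leq\frac2{39}<\frac5{96}$ and $p\geq\ch T=(\frac16-\eta)k$. Apply Lemma \ref{lem:start} with $\ve=\frac1{12}$. Then $r\leq5$ and, for $u=1-y$,
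$$\frac u4-\frac{u^2}6\leq\eta,\qquad h\leq3+k\eta+k\,\frac{u(1+u)}6.$$
The function $u/4-u^2/6$ is at least $\frac5{96}$ on $[\frac14,1]$, so $u\leq\frac14$. Therefore $u(1+u)/6\leq u/4-u^2/6\leq\eta$, and $h\leq3+2k\eta$.
\end{proof}

From now on $O(1)$ denotes a quantity bounded independently of $S$.

\begin{proposition}\label{prop:middle}
Suppose $e>\frac5{13}k$. If $p\geq k/50$, or if $p\geq k/400$ and $k\leq7.7\chi$, then $h\leq3\delta-k/500+O(1)$.
\end{proposition}

\begin{proof}
We use Lemma \ref{lem:start} with $\ve=10^{-4}$. Note that $y/2-y^2/6$ is increasing on $[0,1]$, and that $3\delta-e=(5e-3k)/4$.

In the first case let $t=\max\{\frac1{50},\frac12-\frac ek\}<\frac3{26}$, so that $p\geq tk$. Then $y\geq y_0:=\sqrt{6(t-\ve)}$, with $0.345<y_0<0.833$, and $e/k\geq\frac12-y_0^2/6-\ve$. Hence
$$3\delta-h\geq k\Big(\frac{(3y_0-1)(1-y_0)}8-\frac54\ve\Big)-O(1)\geq\frac k{500}-O(1).$$
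In the second case $y\geq0.12$, so $h\leq e-0.0576\,k+O(1)$. On the other hand $e\geq\frac{43}{77}k$ gives $3\delta-e\geq-0.052\,k$.
\end{proof}

We are thus left with the surfaces for which
\begin{equation}\label{eq:small}
p<k/50,\qquad\text{and}\qquad p<k/400\ \text{ if }\ k\leq7.7\chi.
\end{equation}
For these $\ch T<k/50$, and \eqref{eq:noether} gives
\begin{equation}\label{eq:ebound}
e<3\delta+\tfrac3{20}k.
\end{equation}

\section{Fibred surfaces}\label{S:fibred}

Let $f:S\to B$ be a fibration of genus $g$, with general fibre $F$, and set $K_f=K-f^*K_B$. A divisor is \emph{vertical} if it is supported on fibres. The kernel of $T\to f^*T_B$ is $\Oc_S(-L)$, where $L=K_f-\sum_t(F_t-F_{t,\rm red})$, the sum being over all fibres.

\subsection{The relative tangent sheaf}

\begin{lemma}\label{lem:rel}
There is a vertical divisor $Z\geq0$ such that $L'=L-Z$ is pseudo--effective and $h^1(\Oc_S(-L'))\leq3g-3$.
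\end{lemma}

\begin{proof}
Choose a finite cover $B'\to B$ over which $f$ has a semistable relatively minimal model $S'\to B'$. Then $K_{S'/B'}$ is nef (see \cite{Be}). Let $X$ be the minimal resolution of the normalization of $S\times_BB'$, with maps $\nu:X\to S$ and $\sigma:X\to S'$. Let $L_X$ be the analogue of $L$ for $X\to B'$.

Vector fields tangent to the fibres of $f$ extend to the fibre product, then to its normalization \cite{Se}, and then to $X$ (see \cite{BW}). So $\nu^*L-L_X$ is effective and vertical. Since $S'$ with its fibres is log canonical, so is $L_X-\sigma^*K_{S'/B'}$. Pushing forward by $\nu$, we find a vertical $\mathbb Q$--divisor $N\geq0$ such that $L-N$ is nef. Set $Z=\lfloor N\rfloor$.

The divisor $L-N+F$ is nef and big, and its round--up is $L'+F$. By the Kawamata--Viehweg theorem, which on a surface needs no normal crossing hypothesis \cite{Sa}, $H^1(\Oc_S(-L'-F))=0$. Thus $H^1(\Oc_S(-L'))$ injects into $H^1(F,T_F)$.
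\end{proof}

\subsection{Base of large genus}

\begin{proposition}\label{prop:bigbase}
If $b\geq2$, then $h\leq e-(4g-7)(b-1)+3g-3$.
\end{proposition}

\begin{proof}
Set $m=2(g-1)(b-1)=\psi(f^*T_B)$. Let $T'$ be the image of $T$ in $f^*T_B$, so that $h\leq h^1(\Oc_S(-L))+h^1(T')$. If $P$ is a sheaf supported on finitely many fibres, and $P'$ is the subsheaf generated by its sections, then Lemma \ref{lem:simple}, applied to the kernel of $H^0(P)\otimes\Oc_S\to P$, gives $h^0(P)\leq-\psi(P')$. We use this twice.

First, $P=f^*T_B/T'$ is the structure sheaf of the critical scheme of $f$, so $P'=P$. The bundle $(R^1f_*\Oc_S)^\vee$ is nef \cite{Fu}, so $H^0(T_B\otimes R^1f_*\Oc_S)=0$ and $h^1(f^*T_B)=3b-3$. Hence
$$h^1(T')\leq3b-3+e-\psi(\Oc_S(-L))-m.$$

Second, let $P=\Oc_S(-L')/\Oc_S(-L)$. Then $P'=J/\Oc_S(-L)$, where $J=\Ii_Y(-K_f+Z')$, with $Y$ finite and $Z'\geq0$ vertical. We have
$$\psi(J)\geq\tfrac12(K_f-Z')\cdot(f^*K_B+Z')=m+\tfrac12(K\cdot Z'-Z'^2)\geq m.$$
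By Lemma \ref{lem:rel}, $h^1(\Oc_S(-L))\leq3g-3+\psi(\Oc_S(-L))-m$. Adding the two estimates gives the assertion.
\end{proof}

\subsection{Fibres of bounded genus}
In the next statement $O(1)$ may depend on a bound for $g$.

\begin{proposition}\label{prop:fibred}
Assume \eqref{eq:small}. If $g\geq3$, or if $b-1\leq k/32$, then $h\leq3\delta-k/160+O(1)$.
\end{proposition}

\begin{proof}
We may suppose $k$ large. If $g\geq3$ and $b-1>k/32$, the assertion follows from Proposition \ref{prop:bigbase} and \eqref{eq:ebound}. So let $b-1\leq k/32$.

\emph{Step 1: a chain.} Let $\Theta$ be the sum of two general fibres. A non--zero $1$--form on $B$, with at most simple poles at the two corresponding points, gives a map $T\to\Oc_S(\Theta)$ with kernel $\Oc_S(-L)$. Let $V$ be the kernel of $H^1(T)\to H^1(\Oc_S(\Theta))$. Its codimension is at most $q+2g\leq k/32+O(1)$. Let $R$ be the kernel of an extension $T_V\to\Oc_S(\Theta)$, with its map $\pi$ to $V\otimes\Oc_S$. Take $\ve=\frac18$ and start a chain.

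The construction stops if we reach $R_i\neq0$ with $P_i=0$. In this case $R_i\cap T\neq0$, because $H^0(R_i)=0$. Being saturated in $T$, it equals $\Oc_S(-L)$. So $R_i$ is an extension of $W_i\otimes\Oc_S$ by $\Oc_S(-L)$. Let $W'$ be the kernel of the induced map $W_i\to H^1(\Oc_S(-L'))$. The inclusion $\Oc_S(-L)\subseteq\Oc_S(-L')$ extends to the preimage of $W'\otimes\Oc_S$ in $R_i$. Let $R_i'$ be the kernel of this extended map. By Lemma \ref{lem:rel}, $R_i/R_i'$ is an extension of a trivial bundle of rank at most $3g-3$ by a subsheaf of $\Oc_S(-L')$, so $R_i'$ is admissible. We let $R_{i+1}$ be a core of $R_i'$, and count this step as long. Now $\pi$ is injective on $R_{i+1}$, and the chain can be completed. Proposition \ref{prop:chain} holds with the same proof, with an extra $O(1)$ in (b). Thus, $n$ being the number of short steps,
\begin{equation}\label{eq:hn}
h\leq k/32+n+O(1).
\end{equation}

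Set $A=T_V/R_0$. It is an extension of a subsheaf of $\Oc_S(\Theta)$ by $R/R_0$, whose slopes are less than $-k/4$. So $A^+$ has rank at most one and degree at most $4g-4$. Applying \eqref{eq:quot} to $A/A^+$, and using $\sqrt{p/6k}<\frac18$, we get
\begin{equation}\label{eq:A}
\ch A\leq p+O(1),\qquad \ch A\leq-\tfrac18\deg A+O(1).
\end{equation}

\emph{Step 2: there is no effective $D$ with $D^2=0$ and $K\cdot D=2$.} By parity and Proposition \ref{prop:chain}(c), every short step has $w(Q_i)\geq\frac12$. Hence
$$n\leq2w(R_0)\leq2(p-\ch T)+k/4+O(1).$$
By \eqref{eq:noether}, \eqref{eq:small} and \eqref{eq:hn},
$$3\delta-h\geq\tfrac3{32}k-\tfrac14\ch T-2p-O(1)\geq0.048\,k-O(1).$$

\emph{Step 3: there is such a divisor $D$.} By \eqref{eq:ebound} and \eqref{eq:hn} it suffices to prove that
\begin{equation}\label{eq:goal}
n\leq e-\tfrac3{16}k+O(1).
\end{equation}
Call \emph{blocks} the sheaf $A$ and the quotients $Q_i$ of the long steps. Their total rank is bounded. Each block has a filtration whose quotients, called \emph{pieces}, either have rank one and degree at most $4g-4$, or are stable of slope less than $-k/4$. The values of $\psi$ on the blocks and on the short quotients add up to $e$. Each short quotient has $\psi\geq1$, by \eqref{eq:psi}.

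Suppose some piece has degree less than $-k/2$. Then the total degree of the blocks is at most $-k/2+O(1)$. Every block $Q$ satisfies $\psi(Q)\geq-\frac38\deg Q-O(1)$, by \eqref{eq:A} and Proposition \ref{prop:chain}(a). This gives \eqref{eq:goal}.

Otherwise all pieces have rank one. For a piece or a short quotient $Q$, set
$$\xi=-c_1(Q),\qquad y=K\cdot\xi/k\leq\tfrac12,\qquad\alpha=\tfrac12D\cdot\xi\in\tfrac12\mathbb Z.$$
The numbers $\alpha$ add up to $1$. Since $\xi-\alpha K$ is orthogonal to $D$, its square is non--positive, that is $\xi^2\leq(2\alpha y-\alpha^2)k$. Therefore
$$\psi(Q)\geq k\Big(\frac y2-\alpha y+\frac{\alpha^2}2\Big)=\frac k4\big(\alpha+(\alpha-2y)(2\alpha-1)\big).$$
If $\alpha>0$, this gives $\psi(Q)\geq\alpha k/4\geq1+\alpha(k/4-2)$. If $\alpha\leq0$ and $Q$ is a piece, it gives $\psi(Q)\geq-O(1)$, because $y\geq-(4g-4)/k$. Summing, $e\geq n+k/4-O(1)$, and \eqref{eq:goal} follows again.
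\end{proof}

\section{Surfaces without fibrations of small genus}\label{S:nonfibred}

In this section $\ve=10^{-4}$ and $\gamma=1/\ve$. We fix an integer $g_0\geq\gamma$, and assume that $S$ has no fibration of genus at most $g_0$. We set $\lambda=1+k/g_0$ and write $O(\lambda)$ for a quantity bounded by $\lambda$ times a constant independent of $S$ \emph{and of $g_0$}. Both $g_0$ and $k$ are supposed to be sufficiently large. Our aim is:

\begin{proposition}\label{prop:nonfibred}
If \eqref{eq:small} holds, then $h\leq3\delta-k/100+O(\lambda)$.
\end{proposition}

\subsection{Divisors of small degree}
By the Hodge index theorem, a class of bounded degree has non--positive square once $k$ is large. Let $\Cc$ be the set of irreducible curves of degree at most $\gamma$. It is countable. Otherwise infinitely many of its members would be numerically equivalent, hence disjoint, and (F4) would give a fibration of genus at most $g_0$.

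Let $\xi$ be an integral class with $\xi^2=0$ and $|K\cdot\xi|\leq\gamma$. Then
\begin{equation}\label{eq:orth}
\xi\cdot\Gamma=0\qquad\text{for all }\Gamma\in\Cc.
\end{equation}
Indeed $\Gamma^2\geq-\gamma-2$ and $(\Gamma\pm(\gamma+2)\xi)^2\leq0$.

Call an effective divisor $D\neq0$ \emph{isotropic} if $D^2=0$ and $K\cdot D\leq\gamma$. Let $\Dd$ be the set of minimal isotropic divisors. By \eqref{eq:orth}, Zariski's lemma and the Hodge index theorem, the members of $\Dd$ are connected, pairwise disjoint, numerically proportional, and not multiples of smaller divisors.

\begin{lemma}\label{lem:iso}
One has $|\Dd|=O(\lambda)$. Moreover $q=O(\lambda)$, unless $\Dd=\emptyset$ and the Albanese image of $S$ is a surface.
\end{lemma}

\begin{proof}
Take $n\geq3$ members of $\Dd$. By (F4), each of them has an integral multiple which is a fibre of one fibration. Its genus is $g>g_0$, so these are multiple fibres. With $L$ as in \S\ref{S:fibred}, (F2) gives $0\leq K\cdot L\leq k-(2g-2)(n/2-2)$. Hence $n\leq4+k/g_0$.

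By (F3), every fibration has $b\leq1+\chi/g_0=O(\lambda)$. This bounds $q$ if the Albanese image is a curve. Now let $D\in\Dd$. The geometric genera of its components add up to at most $2\gamma$. So the Albanese variety has a quotient, of dimension at least $q-2\gamma$, in which $D$ is contracted. If $q>2\gamma$, the image of $S$ in this quotient is a curve, because $D^2=0$. We obtain a fibration with $b\geq q-2\gamma$.
\end{proof}

The exceptional case of Lemma \ref{lem:iso} is quickly settled. Two $1$--forms give an injection $T\to\Oc_S^{\oplus2}$. It extends to $T_V$, for a subspace $V\subseteq H^1(T)$ of codimension at most $2q\leq2\chi+6$. The kernel $R$ of the extension injects into $V\otimes\Oc_S$, and $T_V/R_0$ has non--positive slopes. Since $\Dd=\emptyset$, all short steps of a chain have $w(Q_i)\geq\frac12$. By \eqref{eq:quot},
$$h\leq2\chi+2w(R_0)+O(1)\leq2\chi+2(p-\ch T+\ve k)+O(1).$$
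By \eqref{eq:noether} and \eqref{eq:small},
$$3\delta-h\geq\tfrac18k-\tfrac1{12}\ch T-2p-2\ve k-O(1)\geq0.08\,k-O(1).$$
So from now on we assume $q=O(\lambda)$.

\subsection{A modified canonical curve}

\begin{lemma}\label{lem:theta}
There is a non--negative combination $\Theta$ of the members of $\Dd$, with $K\cdot\Theta=O(\lambda)$, such that a general $C\in|K+\Theta|$ has the following property. Every $D\in\Dd$ has a component of positive degree whose multiplicity in $C$ is smaller than its multiplicity in $D$.
\end{lemma}

\begin{proof}
Let $\Theta_0$ be a non--negative combination of the members of $\Dd$ with $h^0(K+\Theta_0)=p_g$. Then $H^0(\omega_{\Theta_0})$ injects into $H^1(K)$, so $\frac12K\cdot\Theta_0=\chi(\omega_{\Theta_0})\leq q$. We may therefore take $\Theta_0$ maximal. For every $D\in\Dd$, some member of $|K+\Theta_0+D|$ does not contain $D$. Set $\Theta=\Theta_0+\sum_{D\in\Dd}D$. As the members of $\Dd$ are disjoint, a general $C$ contains none of them.

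Write $C-D=C'-Z$, with $C',Z\geq0$ having no common component, so that $Z\neq0$. If $Z$ were supported on $(-2)$--curves, \eqref{eq:orth} would give $0=(C-D)\cdot Z\geq-Z^2>0$. So $Z$ has a component of positive degree.
\end{proof}

For each $D\in\Dd$ we choose one such component and call it \emph{marked}. Its multiplicity in $C$ is less than $\gamma$. We have $\Theta^2=0$, and we may assume $K\cdot\Theta\leq k/2$.

Write $C=M+\Phi$, where $\Phi$ is the fixed part. The system $|K+\Theta|$ has dimension at least $\chi-2\geq k/9-2$. If it were composed with a pencil, the curves of the pencil would belong to $\Cc$, which is impossible. So $M$ is irreducible, $M\notin\Cc$ and, as $S$ is not ruled, $M^2\geq2h^0(M)-4\geq2\chi-6$. If $k\leq7.7\chi$, then $M^2\geq k/4$, and so $K\cdot M\geq k/2$. Therefore
\begin{equation}\label{eq:fixed}
2K\cdot\Phi\leq k+O(\lambda)\qquad\text{if }k\leq7.7\chi.
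\end{equation}

Let $\Sigma$ be the union of the unmarked components of $\Phi$ which are $(-2)$--curves, or lie in an effective divisor $D$ with $K\cdot D=1$ and $D^2=-1$. Let $\rho$ be the number of its irreducible components.

\begin{lemma}\label{lem:sigma}
The curve $\Sigma$ is negative definite, and $\dim H^1_\Sigma(S,T)\leq3\rho$.
\end{lemma}

\begin{proof}
The reflections in the $(-2)$--curves of $S$ generate a finite group which fixes $K$. The average $\xi^*$ of the orbit of a class $\xi$ is its projection orthogonal to all $(-2)$--curves. If $\Gamma$ is an irreducible curve of positive degree, then $\Gamma^*=\Gamma+\sum a_EE$ with $a_E\geq0$. Here $a_E>0$ exactly when $E$ is joined to $\Gamma$ by $(-2)$--curves.

Let $\Gamma,\Gamma'$ be components of $\Sigma$ of degree one, possibly equal, lying in divisors $D,D'$ as above. Then $\Gamma^*=D^*$ and $\Gamma'^*=D'^*$. For $\tau$ in the group, $\xi=\tau D+D'$ has non--positive square, so $\tau D\cdot D'\leq1$. Suppose equality holds. Then $\xi^2=0$, and \eqref{eq:orth} gives $\xi=\Gamma^*+\Gamma'^*$. Since $\xi-\Gamma-\Gamma'$ is an integral combination of $(-2)$--curves, $\Gamma^*+\Gamma'^*$ is an integral effective divisor. It is isotropic, so $\Gamma$ or $\Gamma'$ is marked, a contradiction.

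Thus $\tau D\cdot D'\leq0$ for all $\tau$. Averaging, $\Gamma^*\cdot\Gamma'^*\leq0$ and $(\Gamma^*)^2<0$. So distinct curves $\Gamma,\Gamma'$ are disjoint and are not joined by $(-2)$--curves. Hence each connected component of $\Sigma$ is negative definite and has degree at most one. For the second assertion we may assume $\Sigma$ connected.

We use Wahl's vanishing theorem \cite[Theorem C]{Wa}: if $E=\bigcup E_j$ is the exceptional curve of the minimal good resolution $X$ of a normal complex surface singularity, then $H^1_E(X,T_X(-\log E))=0$. Let $X\to S$ be the minimal sequence of blow--ups after which the reduced total transform $E$ of $\Sigma$ has simple normal crossings. Then
$$\dim H^1_E(T_X)\leq\sum_jh^1(N_{E_j/X})=\sum_j\big(K_X\cdot E_j+1-g(E_j)\big).$$
Consider one of the blow--ups, at a point of multiplicity $m$ of the reduced total transform. It increases the last sum, computed with geometric genera, by $m$. It increases the dimension of the local cohomology by $2$, because the tangent sheaf of the blow--up is contained in the pull--back of the tangent sheaf, with quotient $\Oc_{\Pp^1}(1)$. Hence
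$$\dim H^1_\Sigma(T)\leq K\cdot\Sigma+\rho+\sum(m-2).$$
Now $2p_a(\Sigma)-2=K\cdot\Sigma+\Sigma^2\leq0$. So $\Sigma$ has at most one singular point which is not a node, and this is an ordinary cusp, a tacnode or an ordinary triple point. In each case $\sum(m-2)\leq1$. We get $\dim H^1_\Sigma(T)\leq\rho+2\leq3\rho$.
\end{proof}

\subsection{The count on the canonical curve}
Since $T\simeq\Omega(-K)$, the curve $C$ gives an exact sequence
$$0\to T\to\Omega(\Theta)\to P\to0,\qquad P=\Omega(\Theta)|_C.$$

\begin{lemma}\label{lem:hodge}
One has $h\leq h^0(P)+10\chi-k-\rho+O(\lambda)$.
\end{lemma}

\begin{proof}
We have $\chi(\Omega(\Theta))=k-10\chi$ and $h^2(\Omega(\Theta))=h^0(\Omega(-\Theta))\leq q$. By the cohomology sequence, it suffices to show that the cokernel of $H^1(T)\to H^1(\Omega(\Theta))$ has dimension at least $\rho-K\cdot\Theta$.

Let $\Sigma'$ be obtained from $\Sigma$ by deleting the components of $\Theta$ of positive degree. By \eqref{eq:orth}, a connected component of $\Sigma'$ is either disjoint from $\Theta$, or consists of $(-2)$--curves orthogonal to $\Theta$. So $\Oc_S(\Theta)$ is trivial near $\Sigma'$. Pulling back to the normalizations $\tilde\Gamma$ of the components of $\Sigma'$ gives a map
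$$H^1(\Omega(\Theta))\to\bigoplus_{\Gamma\subseteq\Sigma'}H^1(\tilde\Gamma,\omega_{\tilde\Gamma}).$$
It kills the image of $H^1(T)$, since $\Sigma'\subseteq C$. On the cycle classes in $H^1_{\Sigma'}(\Omega)\simeq H^1_{\Sigma'}(\Omega(\Theta))$ it is given by the intersection matrix of $\Sigma'$. So it is surjective, by Lemma \ref{lem:sigma}.
\end{proof}

Set $W=H^0(P)$, and let $R$ be the kernel of $W\otimes\Oc_S\to P$. Then $H^0(R)=0$, $\rk R=h^0(P)$ and $-\deg R\leq2K\cdot C\leq3k$. Let $R_0$ be a core of $R$, and set $w_0=w(R_0)$.

\begin{lemma}\label{lem:weight}
One has $w_0\leq12\chi-\frac32k+2p+2\ve k+O(\lambda)$.
\end{lemma}

\begin{proof}
The extension $T_W$ defined by the coboundary $W\to H^1(T)$ is the fibre product of $\Omega(\Theta)$ and $W\otimes\Oc_S$ over $P$. Its projection to $\Omega(\Theta)$ has kernel $R$. So $A=T_W/R_0$ is torsion--free, of rank $r\leq2+3/2\ve$, and maps to $\Omega(\Theta)$ with kernel $R/R_0$. We have
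$$w_0=\ch A-\ch T-\ve\deg R_0\leq\ch A-\ch T+2\ve k+O(\lambda),$$
and $\ch(A/A^+)\leq p$ by \eqref{eq:quot}. It remains to show that $\ch A^+\leq p+O(\lambda)$. We may assume $\ch A^+>0$.

Filter $A^+$ with stable quotients of positive slopes. Write their first Chern classes as $y_jK+\eta_j$, with $K\cdot\eta_j=0$. Since $R/R_0$ has negative slopes, $\deg A^+\leq\deg\Omega(\Theta)\leq2k$, so $\sum y_j\leq2$. Then (F1) and $\ch A^+>0$ give $-\eta_j^2\leq4rk$. The projection of $\Theta$ orthogonal to $K$ has square $-(K\cdot\Theta)^2/k$. By the Cauchy--Schwarz inequality, $\Theta\cdot c_1(A^+)=O(\lambda)$.

Thus $G=A^+(-\Theta)$ has $\ch G=\ch A^++O(\lambda)$. Now $G^+\in\Gg$, and the slopes of $G/G^+$ lie in $[-K\cdot\Theta,0]$. By \eqref{eq:bog}, $\ch G\leq p+r(K\cdot\Theta)^2/2k=p+O(\lambda)$.
\end{proof}

\begin{lemma}\label{lem:deficiency}
One has $h^0(P)\leq w_0+\min\{w_0,\ \frac13K\cdot\Phi+\rho\}+O(\lambda)$.
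\end{lemma}

\begin{proof}
We construct a chain, choosing the points $x_i$ as follows. If possible, take $x_i\in\Supp P_i$ on no curve of $\Cc$. Such a step is not deficient, by Proposition \ref{prop:chain}(c).

If this is not possible, call the step \emph{special}. Then $P_i$ is a torsion sheaf. As $R_i$ is saturated in $R$, we have $R_i=R\cap(W_i\otimes\Oc_S)$, so $P_i\subseteq P$. Since $P$ is pure and $M\notin\Cc$, the support of $P_i$ is a union of components of $\Phi$, and $c_1(P_i)\leq2\Phi$ as cycles. Choose one of these components $\Gamma_i$, not in $\Sigma$ if possible. Take $x_i$ on $\Gamma_i$ and on no other curve of $\Cc$. If the step is deficient, then $\Gamma_i$ is a component of $D_i$.

By Proposition \ref{prop:chain},
$$h^0(P)\leq w_0+\sum_{i\ \rm deficient}(1-w(Q_i))+O(1).$$

First consider the deficient steps for which $D_i$ contains a marked curve. They include all those with $D_i^2=0$. Take a maximal run of consecutive short steps. By \eqref{eq:torsion}, from its first special step onwards the divisors $D_i$ add up to at most $2\Phi$. So the run has at most $2\gamma|\Dd|$ steps of this kind. There are at most $1+3/\ve$ runs, so these steps contribute $O(\lambda)$.

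The other deficient steps have $D_i^2=-1$. For them $1-w(Q_i)\leq\frac12\leq w(Q_i)$, so they contribute at most $w_0$. This proves the first half of the estimate.

For the second half, note that these $D_i$ have odd degree. Their total degree is at most $2K\cdot\Phi$, as one sees from the degree of $R_i$ at the first special step. Those of degree at least $3$ satisfy $1-w(Q_i)\leq\frac16K\cdot D_i$, and those of degree $1$ satisfy $1-w(Q_i)\leq\frac16K\cdot D_i+\frac13$. So it suffices to show that at most $3\rho$ of them have degree $1$.

At the first such step, $\Gamma_i$ is unmarked and lies in $D_i$, so $\Gamma_i\subseteq\Sigma$. By our choice of $\Gamma_i$, the whole support of $P_i$ lies in $\Sigma$. Hence
$$W_i\subseteq H^0_\Sigma(P)\subseteq H^1_\Sigma(T).$$
By Lemma \ref{lem:sigma}, $\rk R_i\leq3\rho$, and at most $3\rho$ steps remain.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nonfibred}]
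By Lemmas \ref{lem:hodge} and \ref{lem:deficiency},
$$h\leq10\chi-k+w_0+\min\{w_0,\tfrac13K\cdot\Phi\}+O(\lambda).$$
If $k>7.7\chi$, we bound the minimum by $w_0$. Lemma \ref{lem:weight} and \eqref{eq:small} give
$$3\delta-h\geq k-7\chi-4p-4\ve k-O(\lambda)\geq\big(\tfrac1{11}-0.0804\big)k-O(\lambda).$$
If $k\leq7.7\chi$, then by \eqref{eq:fixed} the minimum is at most $\frac25w_0+\frac35\cdot\frac k6+O(\lambda)$. Hence
$$3\delta-h\geq\tfrac15\chi-\tfrac{14}5(p+\ve k)-O(\lambda)\geq0.018\,k-O(\lambda).$$
In both cases the coefficient of $k$ exceeds $\frac1{100}$.
\end{proof}

\section{Conclusion of the proofs}\label{S:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Part (i) is Proposition \ref{prop:high}.

For (ii) we have $\chi=\chi_f+b-1$ and $k=K_f^2+8(b-1)$. Proposition \ref{prop:bigbase} gives
$$h\leq e-(b-1)+3=3\delta+3-(15\chi_f-2K_f^2).$$
A relatively minimal fibration of genus $2$ satisfies $K_f^2\leq7\chi_f$ (see \cite{Xi}). So $h\leq3\delta+3-\chi_f$.

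For (iii), fix $g_0$ so large that \S\ref{S:nonfibred} applies and the error term in Proposition \ref{prop:nonfibred} is at most $k/200+O(1)$. If \eqref{eq:small} fails, we apply Proposition \ref{prop:middle}. If it holds and $S$ has a fibration of genus at most $g_0$, then $g\geq3$ or $b\leq1$, and we apply Proposition \ref{prop:fibred}. Otherwise we apply Proposition \ref{prop:nonfibred}. In all cases $h\leq3\delta-k/500+O(1)$, which proves (iii) for $k$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The inequality follows from Theorem \ref{thm:main2} and (F3). It is strict in case (iii), and in case (i) if $\delta>0$. If $\delta=0$, then $S$ is a ball quotient (see \cite{Ya}, \cite[Chapter VII]{BHPV}), and $h=0$ by \cite{CV}. So equality requires a genus $2$ fibration with $\chi_f=0$, that is, a fibre bundle.

Let $S$ be such a bundle. Then $b\geq2$ and $S=(B'\times F)/G$, where $G\subseteq\operatorname{Aut}(F)$ is the monodromy group and acts freely on $B'$. We have $\delta=b-1$ and
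$$H^1(S,T)=H^1(B,T_B)\oplus H^1(F,T_F)^G.$$
So $h=3\delta+3$ if and only if $G$ acts trivially on $H^0(F,2K_F)$. The bicanonical map of $F$ is the quotient by the hyperelliptic involution. Hence this happens if and only if $G$ is contained in the group generated by that involution. In this case $B$ and $F$ can be deformed freely, and $M(S)=3b=h$.
\end{proof}

\section{An application to Hilbert schemes and projections}\label{S:hilb}

We finally return to the setting of \cite[\S7]{CF}. Let $\varphi:S\to\Pp^r$ be a morphism which is generically finite onto its image. Set $H=\varphi^*\Oc_{\Pp^r}(1)$, and let $N_\varphi$ be the cokernel of $d\varphi$. If $\varphi$ is an embedding, $H^0(N_\varphi)$ is the tangent space to the Hilbert scheme. If $\varphi$ is a general projection to the plane, it is the space which \cite{CF} estimates by Clifford's theorem on the ramification curve.

\begin{theorem}
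If $K^2\geq k_0$, then
$$h^0(S,N_\varphi)\leq(r+1)h^0(S,H)+q+2+3(9\chi-K^2).$$
Equality holds if $S=B\times F$, with $F$ of genus $2$, and $H$ is the exterior product of line bundles of large degree on the factors.
\end{theorem}

\begin{proof}
The Euler sequence gives $h^0(\varphi^*T_{\Pp^r})\leq(r+1)h^0(H)-1+q$, and $h^0(N_\varphi)\leq h^0(\varphi^*T_{\Pp^r})+h$. Now apply Theorem \ref{thm:main}.

For the product, $H^1(H)=H^2(H)=0$. So the first inequality is an equality, and $H^1(\varphi^*T_{\Pp^r})\simeq H^2(\Oc_S)$. The map from $H^1(T)$ to this space is, up to a non--zero factor, the cup product with $c_1(H)$. It vanishes, because $H$ extends to all deformations of $B\times F$. Hence the second inequality is an equality as well.
\end{proof}

\end{document}
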